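\documentclass{amsart}

\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{enumerate}

\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\s{\mathbb{S}}
\def\d{\mathbb{D}}
\def\z{\mathbb{Z}}
\def\pgot{\mathfrak{p}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Proper harmonic embeddings in $\r^3$]{On proper harmonic embeddings of open Riemann surfaces in $\r^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C43; 53C42, 30F15}
\keywords{Harmonic embeddings of Riemann surfaces, proper maps, Runge approximation}

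\begin{abstract}
We prove that every open Riemann surface can be properly embedded in $\r^3$ by harmonic functions, with arbitrarily prescribed flux. This determines the optimal dimension in the Greene--Wu embedding theorem for orientable surfaces. The case of the unit disc disproves a conjecture of Alarc\'on and L\'opez.
\end{abstract}

\maketitle

\section{Introduction}

A map from a Riemannian manifold into a Euclidean space is {\em harmonic} when the Laplacian annihilates its coordinates. Non-compact manifolds carry many such maps: Greene and Wu \cite{GW} showed in 1975 that every open Riemannian $n$-manifold has a proper harmonic embedding into $\r^{2n+1}.$ For $n=2$ only the conformal class of the metric matters, and their theorem places every open Riemann surface in $\r^5.$

Harmonic surfaces in $\r^3$ are the natural generalization of minimal surfaces, which are the ones with a conformal harmonic parameterization. Their study goes back to Klotz \cite{K}. Alarc\'on and L\'opez \cite{AL2} developed the theory of those with finite total curvature, and obtained proper embeddings with no minimal counterpart, such as a sphere with three ends and Weber's torus with two. Many more were found by Connor, Li and Weber \cite{CLW} and by Connor \cite{C}. These examples come from explicit meromorphic data, so they are conformally punctured compact surfaces. They leave open the basic question of which Riemann surfaces occur as properly embedded harmonic surfaces in $\r^3.$

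For an arbitrary open Riemann surface, the closest results are due to Alarc\'on and L\'opez. They constructed proper harmonic (even minimal) {\em immersions} into $\r^3$ \cite{AL1}, and later proper harmonic embeddings into $\r^4$ \cite{AL3}. They expected the dimension four to be the least possible, and conjectured that the unit disc $\d$ has no proper harmonic embedding into $\r^3$ \cite[Remark 1.3]{AL3}. Several rigidity theorems point in that direction. By Heinz \cite{H}, there is no harmonic diffeomorphism $\d\to\r^2.$ A properly embedded minimal surface in $\r^3$ is never conformal to $\d$ \cite{MR}, and it has at most countably many ends \cite{CKMR}.

We show that harmonic embeddings are subject to no conformal or topological restriction. Recall that the {\em flux} of a harmonic map $X:M\to\r^3$ is the homomorphism $H_1(M,\z)\to\r^3$ given by $\gamma\mapsto\int_\gamma *dX.$

\begin{quote}
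{\bf Theorem I.}
{\em Every open Riemann surface $M$ admits a proper harmonic embedding $X:M\to\r^3.$ The flux of $X$ can be any given homomorphism $\pgot:H_1(M,\z)\to\r^3.$}
\end{quote}

The dimension cannot be lowered, since by Heinz's theorem only $\c$ has a proper harmonic embedding into $\r^2.$ Two consequences are immediate. The second one sharpens the classical embedding theorem for open Riemann surfaces in $\c^3.$

\begin{quote}
{\bf Theorem II.}
{\em The following statements hold:
\begin{itemize}
\item A connected Riemannian surface without boundary has a proper harmonic embedding into $\r^3$ if and only if it is orientable and non-compact.
\item Every open Riemann surface has a proper holomorphic embedding into $\c^3$ whose real part is a proper embedding into $\r^3.$
\end{itemize}}
\end{quote}

The difficulty in Theorem I is that self-intersections of surfaces in $\r^3$ are stable, while Runge approximation gives no control outside the set where one approximates. We write $X=(W,h),$ with $h$ the height, so that $X$ is injective when $W$ is injective on each level set of $h.$ The embedding is built on larger and larger compact regions. Throughout, the endpoints of each horizontal section are kept as exposed vertices of its convex hull.

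To prolong the level curves, we start from a smooth model and sweep its Laplacian onto finitely many slits. These lie at different heights, and on each of them only one component of $W$ is singular. Runge's theorem removes these singularities. The uncontrolled part of the image then runs along horizontal lines that miss the rest of the surface. We restore the convex position of the endpoints in a way that allows the step to be repeated with a uniform gain, and this gives properness. Saddle points of $h,$ handles and new ends are added along arcs.

Some ingredients have earlier sources. Approximating along attached arcs, and deforming one coordinate while another keeps the surface in place, are techniques from \cite{AL1}. An induction that never creates self-intersections, treating one coordinate at a time, is used in \cite{AL3}. Exposed boundary points, in a different sense, are central to the embeddings into $\c^2$ of Forstneri\v c and Wold \cite{FW}.

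Section \ref{sec:approx} contains the approximation tools, and Section \ref{sec:exposed} introduces the embeddings on which the induction runs. The main step, Proposition \ref{pro:main}, is proved in Section \ref{sec:level}. Section \ref{sec:arcs} treats the extension along arcs, and the theorems are proved in Section \ref{sec:proof}.

\section{Approximation by harmonic functions}\label{sec:approx}

We fix an open Riemann surface $M$ and a conformal metric on it, with Laplacian $\Delta,$ gradient $\nabla$ and complex structure $J.$ A {\em region} is a compact connected surface in $M$ with smooth boundary. A property holds {\em near} a set if it holds on a neighborhood of it.

Let $D\Subset M$ be a smoothly bounded domain containing the sets under discussion, and let $G$ be its Green operator, so that $\Delta Gf=f.$ We shall use the standard estimate
\begin{equation}\label{eq:green}
\|Gf\|_{C^1(\overline D)}\leq C\|f\|_{L^3(D)}.
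\end{equation}
The first lemma is the harmonic version of an argument of Hartogs and Rosenthal \cite{HR}.

\begin{lemma}\label{lem:thin}
Let $S$ be the union of a region $K$ and finitely many smooth compact arcs. Let $u$ be smooth near $S$ and harmonic near $K.$ Then $u$ is the $C^1$ limit, on a neighborhood of $S,$ of functions that are harmonic near $S$ and on a fixed neighborhood of $K.$
\end{lemma}
\begin{proof}
Take $u-G(1_N\Delta u),$ where $N$ is a neighborhood of the arcs with small area, and apply \eqref{eq:green}.
\end{proof}

The second one sweeps a density onto parallel slits, with control of the derivative in their direction.

\begin{lemma}\label{lem:sweep}
Let $x+\imath y$ be a conformal coordinate near a compact set $B\subset D.$ Let $f$ be smooth with compact support in an open set $B'\subset B,$ let $A_0\subset\r$ be finite, and let $\epsilon>0.$ Then there are a finite set $A\subset\r-A_0$ and a continuous function $\varphi$ on $D$ such that:
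\begin{enumerate}[\rm (i)]
\item $\Delta\varphi=-f+\sum_{a\in A}\nu_a,$ where $\nu_a$ is a signed measure with compact support in $B'\cap\{x=a\};$
\item $\partial_y\varphi$ is continuous on $B,$ and $|\varphi|+|\partial_y\varphi|<\epsilon$ there;
\item the $C^1$ norm of $\varphi$ on $D-B'$ is less than $\epsilon.$
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\rho\Delta=\partial_x^2+\partial_y^2,$ and take a grid $x_k=x_0+k\eta,$ $k\in\z,$ avoiding $A_0.$ For each $y,$ solve $w_{xx}=-\rho f$ on $[x_k,x_{k+1}]$ with zero boundary values. For small $\eta$ this defines a Lipschitz function $w$ with compact support in $B'.$ The functions $w,$ $w_y$ and $w_{yy}$ are continuous and uniformly $O(\eta^2).$ Moreover $\Delta w=-f+w_{yy}/\rho+\sum_k\nu_{x_k},$ where the measures come from the jumps of $w_x.$ By \eqref{eq:green}, $\varphi=w-G(w_{yy}/\rho)$ works when $\eta$ is small.
\end{proof}

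We also need the Lax--Malgrange theorem \cite[\S3.10]{N}: if $U$ is an open subset of an open Riemann surface $N$ and $N-U$ has no compact component, then harmonic functions on $U$ are locally uniform limits of harmonic functions on $N.$

\begin{lemma}\label{lem:runge}
Let $S\subset D$ be compact, and let $Z\Subset D$ be a connected open set not contained in $S.$ Let $\varphi$ be harmonic on $D$ outside a compact subset of $Z.$ Then $\varphi$ is a $C^1$ limit, on compact subsets of $D-Z,$ of functions that are harmonic near $S.$
\end{lemma}
\begin{proof}
Take a connected open set $Z'\Subset Z$ containing the singular set of $\varphi$ and a point $q\notin S.$ Apply the theorem to $N=D-\{q\}$ and $U=D-\overline{Z'}.$
\end{proof}

\begin{remark}\label{re:flux}
We only consider regions, and unions $S$ of regions and arcs, for which $H_1(S,\z)\to H_1(M,\z)$ is injective. By the Behnke--Stein theorem \cite[\S28]{F}, $M$ carries holomorphic 1-forms with arbitrary periods. Hence there are harmonic functions on $M$ whose fluxes are dual to a basis of $H_1(S,\z).$ If a correction term is $C^1$ small along the cycles of this basis, its flux is cancelled by a small combination of these fixed functions. We always make this adjustment, so {\em approximations will not change the flux.}
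\end{remark}

\section{Exposed harmonic embeddings}\label{sec:exposed}

We write points of $\r^3=\r^2\times\r$ as $(w,x)$ and maps as $X=(W,h).$ The {\em level} of $p\in M$ is $h(p).$ A {\em form} is a linear functional on $\r^2.$ For $n\geq1$ set
\[
T_n=\{|w|\leq1\}\cup\{|w|\leq n,\ |x|\leq n\}\subset\r^3.
\]
Until the proof of Theorem I we fix $n$ and put $T=T_n.$ We denote by $T^x\subset\r^2$ its slice at level $x.$

\begin{definition}
Let $h$ be harmonic near a region $K.$ We call $K$ {\em $h$-convex} if $dh\neq0$ on $\partial K,$ and every critical point of $h|_{\partial K}$ is non-degenerate and is a strict local extremum of $h|_K.$ These maxima and minima are the {\em upper} and {\em lower peaks} of $K.$ The other points of $\partial K$ are {\em tips}.

An {\em exit} of $K$ is a pair $(p,\zeta),$ where $p\in\partial K$ and $\zeta\in\ker dh_p$ is a unit vector that does not point strictly into $K.$
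\end{definition}

A peak carries two exits. A tip carries one, with which we identify it. Near any point of $\partial K,$ each level curve meets $K$ in a connected set, possibly empty.

\begin{definition}
Let $X=(W,h)$ be of class $C^1$ near a compact set $S.$ Let $p\in S$ with $dh_p\neq0,$ and let $\zeta\in\ker dh_p.$ A form $\ell$ {\em exposes} $(p,\zeta)$ in $S$ if $\ell(dW(\zeta))>0$ and
\[
\ell(W(p))>\ell(w)\quad\text{for all } w\in T^{h(p)}\cup\{W(q)\;|\;q\in S-\{p\},\ h(q)=h(p)\}.
\]
An {\em exposed pair} $(K,X)$ consists of a region $K$ and a map $X,$ harmonic near $K,$ such that $X|_K$ is an embedding, $K$ is $h$-convex, and every exit is exposed in $K$ by some form. The pair is {\em $R$-exposed at level $x$} if, for all exits at that level, the form can be chosen with $\ell(W(p))>R|\ell|.$
\end{definition}

\begin{lemma}\label{lem:stable}
Assume that $\ell$ exposes $(p,\zeta)$ in $S$ for the map $X.$ Let $X_k\to X$ in $C^1$ near $S,$ and let $S_k$ be compact sets which eventually lie in every neighborhood of $S.$ Let $(p_k,\zeta_k,\ell_k)\to(p,\zeta,\ell),$ with $p_k\in S_k$ and $\zeta_k\in\ker (dh_k)_{p_k}.$ Suppose that, for some fixed $r>0,$ the level arc of $h_k$ of length $r$ issuing from $p_k$ in the direction $\zeta_k$ meets $S_k$ only at $p_k.$

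Then, for large $k,$ $\ell_k$ exposes $(p_k,\zeta_k)$ in $S_k$ for the map $X_k.$
\end{lemma}
\begin{proof}
Choose a small neighborhood $U$ of $p$ in which, for large $k,$ the level set of $h_k$ through $p_k$ is one arc, shorter than $r,$ and $\ell_k\circ W_k$ has positive derivative along it in the direction of $\zeta_k.$ The other points of $S_k$ on this arc lie behind $p_k,$ so they give smaller values. On the compact set $T^{h(p)}\cup W((S-U)\cap\{h=h(p)\})$ we have $\ell<\ell(W(p)).$ Since $S$ is compact and $T$ is closed, the corresponding inequality holds for large $k.$
\end{proof}

In particular, the forms exposing an exit make up an open convex cone, and each of them exposes all nearby exits. Since the set of exits is compact, an exposed pair stays exposed when $X$ is slightly perturbed among maps harmonic on a fixed neighborhood of $K.$ Being $R$-exposed on a compact set of levels is stable as well.

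\begin{definition}
An {\em extension} of an exposed pair $(K,X)$ is an exposed pair $(K',X')$ such that $K\subset K',$ the maps $X$ and $X'$ have the same flux on $K,$ and $X'(K'-\Int K)\cap T=\emptyset.$ Whenever we assert that an extension exists, it is part of the assertion that $\|X'-X\|_{C^1(K)}$ can be made arbitrarily small.
\end{definition}

With this convention, finitely many successive extensions give an extension.

The {\em trace} of an exposed pair is the map
\[
\tr=(W/|W|,h):\partial K\to\s^1\times\r.
\]
It is injective, because of two boundary points at the same level with images on the same ray, the one nearer to the origin could not be exposed. At a peak $p,$ a positive combination of forms exposing the two exits vanishes on $dW(J\nabla h)$ and is positive on $W(p).$ Hence $\det(W,dW(J\nabla h))\neq0$ at $p,$ and the trace is an embedding. We call the sign of this determinant the {\em sign} of the peak.

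\begin{remark}\label{re:side}
The oriented boundary $\partial K$ has the direction of $J\nabla h$ at upper peaks, and of $-J\nabla h$ at lower peaks. Consider the points of the cylinder just above the trace of an upper peak, or just below the trace of a lower peak. In both cases they lie to the left of the trace if the peak is positive, and to the right if it is negative.
\end{remark}

\section{Extension along level curves}\label{sec:level}

Let $(K,X)$ be an exposed pair, and let $I\subset h(\partial K)$ be a compact interval containing the level of no peak. For $x\in I$ let $p_1(x),\ldots,p_m(x)$ be the tips at level $x.$ Their number $m$ is even, so $m\geq2.$

A {\em system of strips} over $I$ consists of disjoint compact sets $B_1,\ldots,B_m\subset M$ with smooth coordinates $(x,t)\in I\times[-1,4],$ such that $h$ extends harmonically near $K\cup\bigcup B_j$ and, on $B_j,$
\[
h=x,\qquad K\cap B_j=\{t\leq0\},\qquad p_j(x)=(x,0).
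\]
If $y$ is a harmonic conjugate of $h$ on $B_j,$ then $x+\imath y$ is a conformal coordinate, and $\partial_t$ is a non-vanishing multiple of $\partial_y.$ The restriction of a map $Y$ to $B_j$ is written $Y_j(x,t).$

An extension is {\em along the strips} if its height function is still $h$ and its region is
\[
K\cup\bigcup_{j=1}^m\{(x,t)\in B_j\;|\;0\leq t\leq\tau_j(x)\},
\]
where the $\tau_j:I\to[0,4)$ are smooth and supported in $\Int I.$

\begin{proposition}\label{pro:main}
Let $I_0\subset\Int I$ be a compact interval and let $R\geq n.$ Then $(K,X)$ has an extension along the strips which satisfies $\tau_j\geq1$ on $I_0$ for all $j$ and is $R$-exposed at every level in $I_0.$
\end{proposition}

We first fix some data. By Lemma \ref{lem:stable} and a partition of unity, there are unit forms $\ell_j=\ell_j(x),$ smooth in $x\in I,$ and a number $\mu>0,$ such that
\begin{equation}\label{eq:reg}
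\ell_j\text{ exposes }p_j(x),\qquad \ell_j\big(W(p_j(x))-W(p_i(x))\big)>\mu\quad(i\neq j).
\end{equation}
Subtract from the points $W(p_j(x))$ their barycenter and multiply by a small positive constant. This gives vectors $e_j=e_j(x)$ and a number $\delta>0$ with
\begin{equation}\label{eq:e}
|e_j|\leq\mu/2,\qquad \ell_j(e_j)>\delta,\qquad\ell_j(e_j-e_i)>0\quad(i\neq j).
\end{equation}
The data $\ell_j,e_j,\mu,\delta$ will not change. An extension along the strips is {\em regular} at level $x$ if \eqref{eq:reg} holds for its own map and tips. Its {\em reach} is $g(x)=\min_j\ell_j(W(p_j(x))),$ again computed with its own map and tips. After reparameterizing $t,$ the $B_j$ are a system of strips for it too.

\begin{lemma}\label{lem:step}
Let $(K,X)$ now denote the given pair or any extension of it along the strips. Assume that it is regular on a finite union $I_*\subset I$ of compact intervals. Let $E\subset\Int I_*$ be compact and let $\epsilon>0.$

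Then there is an extension along the strips, with $\tau_j$ supported in $\Int I_*$ and $\tau_j\geq1$ on $E,$ and there is a finite union $O$ of open intervals with disjoint closures in $\Int I_*,$ such that the new pair and its reach $g'$ satisfy:
\begin{enumerate}[\rm (a)]
\item On $I_*-O$ the pair is regular and $g'>g-\epsilon.$ On $E-O$ one has $g'>g+\delta.$
\item The pair is $R$-exposed at the levels in $O,$ and $g'>R$ on $\partial O.$
\end{enumerate}
\end{lemma}
\begin{proof}
We only use the part of the strips over $I_*.$ We shall define a map $Y$ and modify it several times without renaming it. The inequalities imposed on $Y$ are strict and range over compact sets. So they survive any correction which is small together with its $t$-derivative and is $C^1$ small near $K.$ By Lemma \ref{lem:stable}, the same is true of the exposing properties in $K.$

\smallskip
\noindent{\em Step 1: A smooth model.}
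Take $t_0\in(0,1/4)$ such that $W$ is harmonic near the points of the strips with $t\leq3t_0.$ Choose smooth functions $\sigma,\chi$ on $[-1,4]$ with $\sigma'>0,$ $\sigma\leq3t_0$ and $\chi'\geq0,$ such that $\sigma(t)=t$ and $\chi(t)=0$ for $t\leq2t_0,$ and $\chi(t)=1$ for $t\geq1.$ Put $Y=W$ on a neighborhood of $K$ that meets the strips only where $t<t_0,$ and
\[
Y_j(x,t)=W_j(x,\sigma(t))+\chi(t)e_j(x).
\]
If $t_0$ is small, \eqref{eq:reg} and \eqref{eq:e} give, for $x\in I_*,$ $t\in[0,4]$ and $i\neq j,$
\begin{gather}
\ell_j(\partial_tY_j(x,t))>0,\label{eq:1}\\
\ell_j(Y_j(x,t)-Y_i(x,t))>\mu,\label{eq:2}\\
\ell_j(Y_j(x,0)-Y_i(x,t))>0,\label{eq:3}\\
\ell_j(Y_j(x,1)-W_j(x,0))>\delta.\label{eq:4}
\end{gather}
Let $b:I_*\to[0,1]$ be smooth, supported in $\Int I_*$ and equal to $1$ on $E.$ Write $s=t-b(x)$ on the strips, and set $K_*=K\cup\{s\leq0\}.$

\smallskip
\noindent{\em Step 2: Sweeping the Laplacian onto slits.}
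Let $f$ be the product of $\Delta Y$ and a cut-off function that equals $1$ near $K_*\cap\{t\geq2t_0\}$ and is supported in $\{x\in\Int I_*,\ t_0<t<2\}.$ Then $\Delta Y-f$ vanishes near $K_*.$

Given $j$ and $x_0\in I_*,$ choose two independent unit forms close to $\ell_j(x_0).$ For $x$ near $x_0,$ both expose $p_j(x)$ and satisfy \eqref{eq:1} and \eqref{eq:3} in place of $\ell_j(x).$ Their kernels span $\r^2.$ By a partition of unity, $f$ is therefore a finite sum of terms $f_\iota V_\iota$ of the following kind: $V_\iota$ is a constant vector in the kernel of one of these forms, and $f_\iota$ is a scalar function supported in the corresponding strip, at levels where that form has the stated properties.

Apply Lemma \ref{lem:sweep} to each $f_\iota,$ avoiding the levels already used, and add the resulting maps $\varphi_\iota V_\iota$ to $Y.$ Inequalities \eqref{eq:1}--\eqref{eq:4} persist, and now
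\begin{equation}\label{eq:lap}
\Delta Y=F+\sum_{a\in A}\nu_aV_a,\qquad\text{$F$ bounded and zero near $K_*.$}
\end{equation}
Here $A\subset\Int I_*$ is finite, and $\nu_a$ has compact support in the slit $\{x=a,\ t_0<t<2\}$ of a {\em single} strip $B_{j(a)}.$ Furthermore, there is a unit form $u_a$ with $u_a(V_a)=0$ such that, for $x$ near $a,$
\begin{equation}\label{eq:u}
u_a\text{ exposes }p_{j(a)}(x)\text{ in $K$ and satisfies \eqref{eq:1} and \eqref{eq:3} in place of }\ell_{j(a)}.
\end{equation}
From now on \eqref{eq:3} is needed only for the forms $u_a.$

\smallskip
\noindent{\em Step 3: Dilating at the levels of the slits.}
The following is done for each $a\in A.$ When discussing levels near $a,$ we number the strips so that $j(a)=1,$ and write $u=u_a.$

Let $P_j=W(p_j(a)).$ Take $P$ in the open segment $(P_1,P_2),$ close to $P_1,$ and put $d_j=P_j-P.$ For $x$ near $a$ we have
\begin{equation}\label{eq:d}
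\ell_j(d_j)>0,\qquad\ell_j(d_j-d_i)>0\quad(i\neq j),\qquad u(d_1)>0>u(d_j)\quad(j\geq2).
\end{equation}
Fix $c>\max_{j\geq2}|u(d_j)|.$ Choose a smooth non-decreasing function $\psi$ with $\psi=0$ on $(-\infty,1/2],$ $\psi(1)=1,$ $\psi'>0$ on $[1,2],$ and $\psi(2)|u(d_j)|>c$ for $j\geq2.$ Let $\kappa(x)\geq0$ be a cut-off function, equal to $1$ near $a,$ supported in a small interval where \eqref{eq:u} and \eqref{eq:d} hold. These intervals are taken disjoint for different $a.$ Add
\[
\Lambda\kappa(x)\psi(s)d_j
\]
to $Y_j,$ where $\Lambda>0.$ By \eqref{eq:d}, this preserves \eqref{eq:1}, \eqref{eq:2}, \eqref{eq:4} and \eqref{eq:u} for every $\Lambda.$ It also preserves \eqref{eq:lap}, with a new $F.$

Let $q_j=q_j(x)$ be the point of $B_j$ at level $x$ with $s=1.$ Define the forms
\[
v=-\frac{u}{c\Lambda},\qquad\lambda_j=\frac{\ell_j}{\ell_j(Y(q_j))}\quad(j\geq2),
\]
where $\lambda_j$ is always computed with the current map. As $\Lambda\to\infty$ we have $Y/\Lambda\to0$ on $K.$ At levels near $a,$ we also have $Y_j/\Lambda\to\psi(s)d_j$ together with the $t$-derivative. By \eqref{eq:d} we can thus fix $\Lambda$ so that, at all levels near $a,$
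\begin{gather}
\ell_j(Y(q_j))>R\ \text{ for all }j,\qquad u(Y(q_1))>R,\qquad |v|<1/R,\label{eq:far}\\
v(Y)<1\ \text{ on }K\cup\{s\leq1\},\qquad v(Y_j)>1\ \text{ at }s=2\quad(j\geq2),\label{eq:v}\\
v(\partial_tY_j)>0\ \text{ and }\ \lambda_i(Y_j)<\lambda_j(Y_j)\ \text{ for }1\leq s\leq2\quad(i,j\geq2,\ i\neq j).\label{eq:sector}
\end{gather}

Finally subtract $G(1_NF)$ from $Y,$ where $N$ is the part of the strips with $\dist(x,A)<4\eta.$ By \eqref{eq:green}, we can fix $\eta>0$ so small that all our inequalities persist, and that those stated near $a$ hold for $|x-a|\leq4\eta.$ Now $\Delta Y=\sum\nu_aV_a$ near
\[
S=K_*\cup\{\dist(x,A)\leq3\eta,\ s\leq2\}.
\]

\smallskip
\noindent{\em Step 4: Removing the slits.}
The connected open set
\[
Z_a=\{|x-a|<\eta,\ t_0<t<4\}\subset B_{j(a)}
\]
contains the support of $\nu_a$ and is not contained in $S.$ Lemma \ref{lem:runge} gives a function $\phi_a,$ harmonic near $S,$ which approximates the potential $G\nu_a$ outside $Z_a.$ The map
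\[
W'=Y+\sum_{a\in A}(\phi_a-G\nu_a)V_a
\]
is harmonic near $S.$ Outside the sets $Z_a$ the difference $W'-Y$ is $C^1$ small. On $S\cap Z_a$ the function $u_a(W'-Y)$ is $C^1$ small, because $u_a(V_a)=0.$ Consequently $W'$ satisfies on $S$ all the inequalities above, except those that evaluate a form not proportional to $u_a$ at a point of $Z_a.$

\smallskip
\noindent{\em Step 5: The new boundary.}
Put $O=\{\dist(x,A)<2\eta\}.$ Let $\beta:\r\to[0,1]$ be smooth, equal to $1$ on $O$ and to $0$ where $\dist(x,A)\geq3\eta.$ On $I_*-O$ set $\tau_j=b+\beta$ for all $j.$

For $|x-a|<2\eta$ set $\tau_1=b+1.$ For $j\geq2$ and $\rho\in[0,1)$ consider the form
\[
\omega_j=(1-\rho)\lambda_j+\rho v.
\]
By \eqref{eq:1}, \eqref{eq:v} and \eqref{eq:sector}, $\omega_j(W'_j)$ has positive derivative for $s\in[1,2],$ is at most $1$ at $s=1,$ and exceeds $1$ at $s=2.$ So it equals $1$ at a unique $s_j(x,\rho)\in[1,2).$ This function is smooth, and $s_j(x,0)=1.$

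The map $W'$ is already fixed, so we can choose $\rho_0<1$ with
\begin{equation}\label{eq:rho}
(1-\rho_0)\lambda_j(W')<1\quad\text{on }S\cap Z_a\quad(j\geq2).
\end{equation}
Let $\rho(x)\in[0,\rho_0]$ be smooth, equal to $\rho_0$ for $|x-a|\leq\eta$ and supported in $|x-a|<2\eta.$ Set $\tau_j(x)=b(x)+s_j(x,\rho(x)).$

The functions $\tau_j$ are smooth and satisfy $\tau_j\geq b.$ They define an $h$-convex region $K'\subset S.$ We check, one level at a time, that $(K',(W',h))$ has the required properties. At levels outside $I_*$ the region has not changed and $W'$ is close to $W.$ At a level $x\in I_*,$ call $\gamma_j$ the arc $\{0\leq t\leq\tau_j(x)\}$ of $B_j.$

Suppose first that $x\notin O.$ By \eqref{eq:1}, $\ell_j(W')$ has positive derivative along $\gamma_j.$ By \eqref{eq:reg} and \eqref{eq:2}, its value at the parameter $t$ exceeds $\max_{T^x}\ell_j,$ its values at the other points of $K$ of level $x,$ and its values at the parameters $t'\leq t$ of the other arcs. Hence $W'$ is injective on the level set, is regular along the arcs, and maps them off $T^x.$ All the arcs end at the same parameter, so \eqref{eq:reg} holds for the new tips. Item (a) now follows from \eqref{eq:1} and \eqref{eq:4}. On $\partial O$ the tips are the $q_j,$ and \eqref{eq:far} gives $g'>R.$

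Suppose now that $|x-a|<2\eta.$ By \eqref{eq:u}, $u(W')$ has positive derivative along $\gamma_1.$ Its values there exceed $\max_{T^x}u$ and its values on the rest of the level set. The arcs $\gamma_j,$ $j\geq2,$ are handled by \eqref{eq:reg}, \eqref{eq:1} and \eqref{eq:2} as before. So $W'$ is again injective on the level set, is regular along the arcs, and maps them off $T^x.$ The tip $q_1$ is exposed by $u,$ and $u(W'(q_1))>R.$

For $j\geq2,$ the function $\omega_j(W')$ equals $1$ at the $j$-th tip and has positive derivative there. It is smaller than $1$ at every other point of the level set:
\begin{itemize}
\item On the part $s\geq1$ of $\gamma_j,$ this holds by monotonicity.
\item On the part $s\geq1$ of $\gamma_i,$ where $i\geq2$ and $i\neq j,$ \eqref{eq:sector} gives $\omega_j(W')<\omega_i(W')\leq1.$
\item In $Z_a$ we have $v(W')<0$ and $\rho=\rho_0,$ so \eqref{eq:rho} applies.
\item The remaining points lie in $K\cup\{s\leq1\}.$ There $\lambda_j(W')<1$ by \eqref{eq:reg}, \eqref{eq:1} and \eqref{eq:2}, and $v(W')<1$ by \eqref{eq:v}.
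\end{itemize}
Finally $|\omega_j|<1/R$ by \eqref{eq:far}. In particular $\omega_j<1$ on $T^x,$ since $R\geq n.$ Thus $\omega_j$ exposes the $j$-th tip, and the pair is $R$-exposed at level $x.$ This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:main}]
We construct successive extensions along the strips, with reaches $g_k,$ and finite unions of compact intervals $I_k\subset I,$ $k\geq1.$ The $k$-th pair will be regular on $I_k$ and $R$-exposed on $I_0-\Int I_k,$ and will satisfy
\[
g_k>R\ \text{ on }I_0\cap\partial I_k,\qquad g_k>\min\{k\delta,R\}\ \text{ on }I_0\cap I_k.
\]
For $k=1,$ apply Lemma \ref{lem:step} with $I_*=I$ and $E=I_0,$ and put $I_1=I-O.$ This step already gives $\tau_j\geq1$ on $I_0.$

Given the $k$-th pair, choose $\epsilon>0$ with $g_k>R+\epsilon$ on $I_0\cap\partial I_k.$ Apply the lemma with $I_*=I_k$ and
\[
E=\{x\in I_0\cap I_k\;|\;g_k(x)\leq R+\epsilon\},
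\]
and put $I_{k+1}=I_k-O.$ Over the compact set $I_0-\Int I_k$ the region is unchanged, so the pair stays $R$-exposed there. The other properties follow from (a) and (b).

Since $\delta$ does not depend on $k,$ we eventually reach $k\delta\geq R.$ The corresponding pair is $R$-exposed on all of $I_0.$
\end{proof}

\section{Extension along arcs}\label{sec:arcs}

\subsection{Absorbing a saddle point}

\begin{lemma}\label{lem:saddle}
Let $(K,X)$ be an exposed pair, and let $\beta$ be an arc from a tip $p$ to a point $q,$ with $\beta\cap K=\{p\}.$ Assume that $h$ is harmonic near $K\cup\beta$ and constant on $\beta.$ Assume also that $q$ is the only critical point of $h$ on $\beta,$ and that it is non-degenerate.

Then there is an extension $(K',(W',h)),$ where $K'$ is obtained by attaching to $K,$ along a short boundary arc, an arbitrarily thin disc around $\beta,$ and $q\in\Int K'.$ The new boundary arc, run from its lower to its upper end, contains exactly two peaks, first an upper one and then a lower one. They are close to $q$ and have opposite signs. The sign of the upper one can be prescribed.
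\end{lemma}
\begin{proof}
There are smooth coordinates $(\xi,\eta)$ near $\beta$ in which
\[
h=h(q)+\xi\eta,\qquad\beta=[-1,0]\times\{0\},\qquad K=\{\xi\leq-1\}.
\]
Indeed, use the Morse lemma at $q,$ continue $\xi$ along $\beta,$ and set $\eta=(h-h(q))/\xi.$

Take independent forms $\ell_+,\ell_-$ exposing $p.$ Extend $W$ smoothly from a neighborhood of $K$ to one of $K\cup\beta,$ in such a way that
\[
\partial_\xi\ell_\pm(W)>0\ \text{ on }\beta,\qquad d(\ell_\pm\circ W)=d\xi\pm3\,d\eta\ \text{ at }q.
\]
We keep $W(\beta)$ so close to $W(p)$ that the finitely many other exits at this level remain exposed in $K\cup\beta.$ By Lemma \ref{lem:thin} and a slight change of $\ell_\pm,$ we may assume in addition that $W$ is harmonic near $K\cup\beta.$ Then $X$ is an injective immersion on $K\cup\beta,$ hence near it, and $X(\beta)\cap T=\emptyset.$ For $|b|\leq3,$ let $\ell_b$ be the convex combination of $\ell_\pm$ with $d(\ell_b\circ W)=d\xi+b\,d\eta$ at $q.$

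For small $\epsilon>0$ let
\[
K'=K\cup\{\xi\geq-1,\ \epsilon\xi+\eta^2\leq\epsilon^2\},
\]
with its two corners filled in so that $h$ remains strictly monotone along the boundary there. The critical points of $h$ on the parabola are $\epsilon(2/3,\pm1/\sqrt3).$ They are an upper and a lower peak, in the stated order. So $K'$ is $h$-convex.

Let us show that all exits are exposed when $\epsilon$ is small. By Lemma \ref{lem:stable}, it is enough to consider exits tending to $\beta$ as $\epsilon\to0.$ We use the forms $\ell_b.$ They all expose $p$ in $K$ and increase along $\beta,$ so we only have to compare an exit with the points of its level in a small fixed neighborhood $U$ of $\beta.$ Let $c$ be the value of $\xi\eta$ at the exit.

If $|c|>\epsilon^2,$ the level set in $K'\cap U$ is a single arc contained in $\{\xi<0\},$ and the vector $(-\xi,\eta)$ points along it towards the exit. Take the form $\ell_\pm$ whose sign is that of $\eta.$ The derivative of $\ell_\pm(W)$ along this vector is
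\[
|\xi|\,\partial_\xi\ell_\pm(W)+\eta\,\partial_\eta\ell_\pm(W).
\]
Near $q$ both terms are positive. Elsewhere the first one dominates, provided $U$ is thin. So this form exposes the exit.

If $|c|\leq\epsilon^2,$ divide the coordinates and $W-W(q)$ by $\epsilon.$ The region becomes $\{\xi+\eta^2\leq1\},$ and $\ell_b(W)$ converges to $\xi+b\eta$ in $C^1$ on compact sets. The ordinate $\eta_0$ of the exit satisfies $|\eta_0-\eta_0^3|\leq1,$ so $|\eta_0|<4/3.$ The function $\xi+2\eta_0\eta$ attains its maximum over the region only at the exit. If the exit is a tip, the derivative of this function in the exit direction is positive. At a peak, this is achieved by a slight change of $b=2\eta_0.$ The proof of Lemma \ref{lem:stable} now gives the required inequalities, in the original coordinates, against the points with $\xi\geq-C\epsilon,$ for any fixed $C\geq1.$ The remaining points of the level have $|\eta|\leq\epsilon.$ At them
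\[
\ell_b(W-W(q))\leq(c_2-c_1C)\epsilon,
\]
with $c_1,c_2>0$ independent of $\epsilon,$ $b$ and $C.$ This is negative if $C$ is large, whereas the value at the exit is positive. Hence the pair is exposed.

At a new peak, $dW(J\nabla h)$ spans the kernel of some $\ell_b,$ and this form is positive on both $W$ and $\partial_\xi W.$ So the sign of the peak is that of $\det(\partial_\xi W,dW(J\nabla h)).$ Up to a sign that depends only on the coordinates, this is the sign of $\eta\det(\partial_\xi W,\partial_\eta W).$ It is opposite at the two peaks, and it is reversed by exchanging $\ell_+$ and $\ell_-$ at the start.
\end{proof}

\subsection{Moving and joining peaks}
An {\em ascending path} in $\s^1\times\r$ is the graph of a continuous map from an interval of levels to $\s^1.$

\begin{lemma}\label{lem:arc}
Let $(K,X)$ be an exposed pair, and let $\alpha$ be a smooth arc leaving $K$ transversally at an upper peak $p.$ Assume that $h$ extends smoothly near $K\cup\alpha$ with positive derivative along $\alpha,$ and that one of the following holds:
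\begin{enumerate}[\rm (i)]
\item $\alpha\cap K=\{p\}$ and $h$ is harmonic near $\alpha.$
\item $\alpha\cap K=\{p,p'\},$ and $\alpha$ ends transversally at $p',$ a lower peak with the same sign as $p.$
\end{enumerate}
Suppose that there is an ascending path over $h(\alpha)$ which starts at $\tr(p),$ ends at $\tr(p')$ in case {\rm (ii)}, and otherwise avoids the trace.

Then there is an extension whose region is the union of $K$ and an arbitrarily thin band around $\alpha.$ In case {\rm (i)}, $h$ is unchanged, and so are the peaks, except that $p$ is replaced by an upper peak close to the end of $\alpha.$ In case {\rm (ii)}, the flux along a cycle running once through $\alpha$ can be prescribed.
\end{lemma}

The symmetric statement holds for descending arcs from lower peaks. The proof also applies to several disjoint arcs at once, if their intervals of levels are disjoint.

\begin{proof}
Let $C^x$ be the convex hull of $T^x\cup W(K\cap\{h=x\}).$ Call $(w,x)$ {\em free} if $w\notin C^x$ and every exit $(q,\zeta)$ at level $x$ is exposed by a form with $\ell(w)<\ell(W(q)).$ By Lemma \ref{lem:stable} and the upper semicontinuity of $C^x,$ the free points form an open set.

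Consider the ray of direction $\theta\in\s^1$ at level $x.$ If $(\theta,x)$ lies on the trace, the ray has no free point. Otherwise its free points form a non-empty open interval, which begins at the point $w_0$ where the ray leaves $C^x.$ The reason is that a form exposing $(q,\zeta)$ attains its maximum over $C^x$ only at $W(q),$ and $W(q)\neq w_0.$

Parameterize $\alpha$ by $x.$ We look for smooth families of points $w(x)$ and non-zero forms $\ell(x)$ such that:
\begin{itemize}
\item whenever $\alpha(x)\notin K,$ the point $(w(x),x)$ is free and $\ell(x)(w(x))>\max_{C^x}\ell(x);$
\item near the ends of $\alpha$ that lie in $K,$ we have $w=W\circ\alpha$ and $\ell(dW(J\nabla h))=0.$
\end{itemize}
These requirements are compatible near $p.$ Indeed, at levels slightly above $h(p)$ there is no point of $K$ near $p.$ Every form exposing an exit at another point $q$ of level $h(p)$ is larger at $W(q)$ than at $W(p).$ A positive combination of forms exposing the two exits at $p$ kills $dW(J\nabla h),$ and strictly separates $W(p)$ from $T^{h(p)}$ and from the image of the rest of the level set. Both facts persist at nearby levels, by Lemma \ref{lem:stable} and compactness. The same applies at $p'.$

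A small half-disc just above $\tr(p)$ misses the trace, and likewise below $\tr(p').$ So we can make the given path smooth, and equal near these points to the one given by the direction of $W\circ\alpha.$ The admissible values of $|w(x)|$ along this path, and then of $\ell(x),$ are non-empty convex sets defined by open conditions. A partition of unity produces $w$ and $\ell.$

Let $\tau(x)$ be a smooth vector field spanning $\ker\ell(x)$ and equal to $dW(J\nabla h)$ near $p.$ Since $\ell(w)>0,$ the function $\det(w,\tau)$ has no zeros. In case (ii), the equality of signs therefore allows us to take $\tau=dW(J\nabla h)$ near $p'$ too. Extend $W$ smoothly from a neighborhood of $K$ to one of $S=K\cup\alpha,$ with
\[
W\circ\alpha=w,\qquad dW(J\nabla h)=\tau\quad\text{along }\alpha.
\]
Then $X$ is an injective immersion on $S,$ and $X(\alpha)\cap T=\emptyset.$ Let the exits of $S$ be those of $K,$ together with both level directions at each point of $\alpha.$ All of them are exposed in $S$: the old ones by freeness, and the new ones by tilting $\ell(x)$ slightly.

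In case (ii) we adjust the flux. Put $\gamma=X\circ\alpha.$ After a small change of $w,$ the vectors $\gamma'(x)$ span $\r^3$ on a subarc away from the ends. Modify $X$ near this subarc, keeping $\gamma$ fixed, so as to add $k(x)\gamma'(x)$ to $dX(J\alpha').$ Here $k$ is any smooth function supported in the subarc. The tangent planes along $\gamma$ do not change, so the properties above remain true. The integral $\int_\alpha*dX$ changes by $\pm\int k\gamma'\,dx,$ which can be any vector.

Now use Lemma \ref{lem:thin} to make $X$ harmonic near $S.$ In case (i) only $W$ is changed. In case (ii) the peaks $p$ and $p'$ move slightly, and we move the ends of $\alpha$ with them. By Lemma \ref{lem:stable}, all exits of $S$ remain exposed.

Finally, add to $K$ a thin band around $\alpha$ whose sides are transversal to the level curves. Fill in the corners, and in case (i) cap off the free end with one upper peak. This is done so that, near $\alpha,$ each level curve meets the new region in a connected set. The new region is $h$-convex. As the width of the band tends to zero, its exits accumulate only at exits of $S.$ Lemma \ref{lem:stable} completes the proof.
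\end{proof}

\section{Proper harmonic embeddings}\label{sec:proof}

\subsection{Adding a collar}
A region $L$ is a {\em thickening} of a region $K$ if $K\subset\Int L$ and $L-\Int K$ consists of annuli, one for each component of $\partial K.$

\begin{lemma}\label{lem:return}
Let $h$ be harmonic near a thickening $L$ of an $h$-convex region $K.$ Let $\gamma\subset L$ be a simple arc meeting $K$ exactly at its two endpoints. Then $h$ is not constant on $\gamma.$ Moreover, $h|_\gamma$ cannot attain its minimum at an upper peak, nor its maximum at a lower peak.
\end{lemma}
\begin{proof}
The arc $\gamma$ and an arc $\gamma_0\subset\partial K$ bound a closed disc $Q\subset L-\Int K.$ An extremum of $h|_Q$ at an interior point of $\gamma_0$ would be a peak of the same type. It would then be a local extremum of $h,$ which is impossible. So both extrema of $h|_Q$ are attained on $\gamma.$ This gives the first assertion. The second follows because $\gamma_0$ contains lower points next to an upper peak, and higher points next to a lower peak.
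\end{proof}

\begin{proposition}\label{pro:collar}
Let $(K,X)$ be an exposed pair, $L$ a thickening of $K,$ $L'$ a thickening of $L,$ and $R\geq n.$ Then there is an extension $(K',X'),$ $R$-exposed at all levels in $[-R,R],$ such that $K'$ is a thickening of $L$ contained in $\Int L'.$
\end{proposition}
\begin{proof}
We first prepare the height function. By the Lax--Malgrange theorem we may assume that $h$ is harmonic on $\Int L'.$ Choose a thickening $L_1\subset\Int L'$ of $L$ with analytic boundary, and a number $H>\max\{R,\max_{L_1}|h|\}.$

Each component of $\partial L_1$ is the circle $|z|=1$ in a conformal coordinate $z$ on a narrow annulus disjoint from $L,$ with $L_1$ on the side $|z|\leq1.$ Let $D\Subset\Int L'$ be the union of $L_1$ and these annuli. Put $v_N=\kappa\,\Re(z^N)$ on the annuli and $v_N=0$ on the rest of $D.$ Here $\kappa$ is a cut-off function which vanishes near the inner edges and equals $1$ for $|z|\geq r,$ where $r<1.$ Then $\Delta v_N$ is supported in $\{|z|\leq r\}$ and tends to zero uniformly as $N\to\infty.$ Replace $h$ by
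\[
h+(2H+2)(v_N-G\Delta v_N).
\]
For large $N$ this is a small change near $L.$ Near $\partial L_1,$ the new function is $(2H+2)\Re(z^N)$ plus a term bounded in $C^2.$ So at a critical point of $h|_{\partial L_1}$ we have $z^N=\pm1+O(1/N),$ and the first summand determines the signs of the second tangential derivative and of the normal derivative. It follows that $L_1$ is $h$-convex, with upper peaks above $H+1$ and lower peaks below $-H-1.$ We still have $|h|<H$ on $L.$

Take a holomorphic function $\Phi$ on $M$ without critical points \cite{GN}. By Sard's theorem, adding $\Re(c\Phi)$ for a small generic $c\in\c$ makes the finitely many critical points of $h$ in $L_1$ non-degenerate. The pair $(K,X)$ is still exposed, and $h$ will not be changed again. The regions in the next steps have $L_1$ as a thickening, and we keep calling them $K.$

\begin{claim}\label{cl:peaks}
After an extension of this kind, all upper peaks lie above $H$ and all lower peaks lie below $-H.$
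\end{claim}
\begin{proof}
Let $p$ be a highest one among the upper peaks with $h\leq H.$ Choose $H'\in(H,H+1)$ so that no upper peak has its level in $(h(p),H'].$

Take a vector field on $L_1$ which is tangent to $\partial L_1$ and equals $\nabla h$ near the critical points of $h.$ We require it to vanish at the peaks of $L_1,$ and $h$ to have positive derivative along it away from these peaks and the critical points. Each non-constant forward trajectory tends to a critical point or to an upper peak of $L_1,$ and only finitely many trajectories tend to critical points. Leave $K$ at $p$ along a short ascending arc, and continue along a generic trajectory. After smoothing, this gives an arc $\alpha\subset\Int L_1$ from $p$ to the level $H',$ along which $h$ has positive derivative. By Lemma \ref{lem:return}, $\alpha\cap K=\{p\}.$

There is also an ascending path from $\tr(p)$ to the level $H'$ that otherwise avoids the trace. Indeed, between consecutive levels of peaks the trace consists of disjoint graphs, and a band between two of them can close up from above only at an upper peak. So the path can be continued through every level in $(h(p),H'].$

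Lemma \ref{lem:arc}-(i) now reduces by one the number of upper peaks with $h\leq H.$ Repeat this, and treat the lower peaks symmetrically.
\end{proof}

From each tip with $|h|\leq H,$ follow the level curve out of $K.$ By Lemma \ref{lem:return}, it does not return to $K$ within $L_1.$ If one of these curves reaches a critical point of $h$ in $L_1,$ absorb that point by Lemma \ref{lem:saddle} and apply Claim \ref{cl:peaks} again. The number of critical points in $L_1-K$ decreases each time, so the process stops.

At that moment all these curves reach $\partial L_1$ without meeting a critical point. They arrive transversally, since the peaks of $L_1$ are at other levels. They are pairwise disjoint by Lemma \ref{lem:return}. The same holds for the levels in a compact interval $I$ slightly larger than $I_0=[-H,H].$ Prolonged a little at both ends, the curves form a system of strips over $I,$ contained in $D,$ with $t=1$ on $\partial L_1.$

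The set $K\cup\{t\leq1\}$ meets $L_1\cap\{|h|<H\}$ in a relatively open and closed subset. So it contains the connected set $L$ in its interior. Proposition \ref{pro:main} gives an extension $(K',X')$ which is $R$-exposed on $I_0$ and satisfies $L\subset\Int K'$ and $K'\subset\Int L'.$ Every step has changed the region by an isotopy in $\Int L',$ so $K'$ is a thickening of $L.$
\end{proof}

\subsection{Adding an end or a handle}

\begin{proposition}\label{pro:top}
Let $(K,X)$ be an exposed pair with flux $\pgot|_{H_1(K,\z)},$ and let $L$ be a region with $K\subset\Int L.$ Assume that each component of $L-\Int K$ meets $K$ in exactly one curve. Assume also that all these components are annuli except one, $P,$ which is a pair of pants or a torus with two holes.

Then there is an extension $(K',X')$ with flux $\pgot|_{H_1(K',\z)}$ such that $L$ is a thickening of $K'.$
\end{proposition}
\begin{proof}
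Let $\Gamma=P\cap K.$ We first show how to create a pair of peaks near any tip $p\in\Gamma.$ Take a small rectangle $Q$ around $p$ in an isothermal coordinate $z=x+\imath y$ with $h=x.$ We choose it so that $K\cap Q$ lies below a graph separating the bottom of $Q$ from its top. Take $z_0\in\Int Q-K$ at the level of $p.$ Let $\phi$ be harmonic near $L,$ except for a singularity $\log|z-z_0|,$ and have zero flux on $K.$ Replace $h$ by $h+\epsilon\phi.$ For small $\epsilon>0$ the pair remains exposed.

By Rouch\'e's theorem the new $h$ has exactly one critical point $q$ in $Q.$ It is non-degenerate and its distance to $z_0$ is of order $\epsilon,$ so $h(q)-h(p)\to0$ as $\epsilon\to0.$ Away from $z_0,$ the level set of $q$ in $Q$ is thus a small perturbation of a vertical segment, and it meets $\partial Q$ at two points. Its component through $q$ is a graph with a single interior vertex, of degree four. If this component missed $\partial Q$ it would enclose two faces, one of them not containing $z_0,$ against the maximum principle. By parity it contains both points of $\partial Q.$ So a level arc joins a tip of $K$ to $q,$ and Lemma \ref{lem:saddle} applies.

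Choose a compact interval $I\subset h(\Gamma)$ containing the level of no peak, and one of the arcs of $\Gamma$ over $I.$ Apply the construction above on this arc at three well separated levels in $\Int I.$ The arc now contains peaks
\[
p_1^+,\ p_1^-,\ p_2^+,\ p_2^-,\ p_3^+,\ p_3^-,
\]
in this order from its lower end, where the $p_i^+$ are upper peaks and the $p_i^-$ are lower peaks. We choose the signs of $p_1^+,p_2^+,p_3^+$ to alternate. Then, for $i=1,2,$ the peaks $p_i^+$ and $p_{i+1}^-$ have the same sign, $h(p_i^+)<h(p_{i+1}^-),$ and there is no peak at the levels in between.

The trace cuts $\s^1\times I$ into discs. Between the levels of $p_i^+$ and $p_{i+1}^-,$ each disc is a single band bounded by two graphs. By Remark \ref{re:side}, the points just above $\tr(p_i^+)$ and those just below $\tr(p_{i+1}^-)$ lie in the same disc. Hence an ascending path joins $\tr(p_i^+)$ to $\tr(p_{i+1}^-)$ in the complement of the trace.

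If $P$ is a pair of pants, join $p_1^+$ to $p_2^-$ by an arc in $\Int P,$ outside the current region, that separates the two components of $\partial P-\Gamma.$ If $P$ is a torus with two holes, note that the pairs $\{p_1^+,p_2^-\}$ and $\{p_2^+,p_3^-\}$ are interlaced on the boundary curve. So they can be joined by two disjoint such arcs that cut the rest of $P$ into an annulus. In both cases the arcs are taken transversal to the boundary. Extend $h$ smoothly, with positive derivative along them, and apply Lemma \ref{lem:arc}-(ii) with the flux given by $\pgot.$
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem I]
Every open orientable surface has a simple exhaustion \cite{FMM}. This is an exhaustion by regions $M_1\Subset M_2\Subset\cdots$ such that $M_1$ is a disc, each component of $M_{n+1}-\Int M_n$ meets $M_n$ in one curve, and all these components are annuli except at most one, which is a pair of pants or a torus with two holes. The first homology of each $M_n$ injects into that of $M.$

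We construct pairs $(K_n,X_n),$ exposed with respect to $T_n$ and with flux $\pgot,$ where $K_n\subset\Int M_{n+1}$ is a thickening of $M_n.$ Let $K_1$ have analytic boundary, let $z$ map it conformally onto $\overline\d,$ and put $X_1=(2,\Im z,\Re z).$ Its exits are exposed by the forms $w_1\pm w_2/4.$

Given $(K_n,X_n),$ take $T=T_n$ and $L=M_{n+1}.$ Apply Proposition \ref{pro:top} if there is a non-annular component. Then apply Proposition \ref{pro:collar} with $R=n+1$ and $L'\subset\Int M_{n+2}.$ The resulting pair $(K_{n+1},X_{n+1})$ is exposed with respect to $T_{n+1}.$ It satisfies
\[
X_{n+1}(K_{n+1}-\Int K_n)\cap T_n=\emptyset,
\]
and $\|X_{n+1}-X_n\|_{C^1(K_n)}$ is as small as we wish.

For each $n$ there is $\epsilon_n\in(0,1)$ such that every map within $\epsilon_n$ of $X_n$ in $C^1(K_n)$ embeds $K_n$ and, if $n\geq2,$ sends $K_n-\Int K_{n-1}$ off $T_{n-1}.$ Choose the approximations so that
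\[
\|X_{n+1}-X_n\|_{C^1(K_n)}<2^{-n}\min\{\epsilon_1,\ldots,\epsilon_n\}.
\]
Then $X_n$ converges to a harmonic map $X:M\to\r^3$ with flux $\pgot.$ This map embeds every $K_n,$ and $|X|>n$ on $K_{n+1}-K_n.$ So $X$ is a proper embedding.
\end{proof}

\begin{proof}[Proof of Theorem II]
An orientable non-compact Riemannian surface is conformal to an open Riemann surface, so Theorem I applies. Conversely, harmonic functions on a compact surface are constant, and a properly embedded surface in $\r^3$ is two-sided, hence orientable.

For the second statement take $\pgot=0.$ Then $X$ is the real part of a holomorphic map $M\to\c^3,$ which is a proper injective immersion because $X$ is.
\end{proof}

\end{document}
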